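\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\AAA}{\mathbb A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\fo}{\mathfrak o}
\DeclareMathOperator{\rk}{rk}
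\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Ni}{Ni}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\title[Hurwitz spaces of reflection groups]{Riemann existence and the irreducibility of Hurwitz spaces for reflection groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By results of Grothendieck and Fulton, a Hurwitz space of $G$-coverings of the line has the same components in characteristic $p$ as over $\CC$ if $p$ does not divide $|G|$. For other primes, components can disappear. We prove that none disappears if the local monodromies have order prime to $p$ and all but one are pseudo-reflections in a faithful representation of $G$ in characteristic different from $p$. Under a condition on subgroups of rank two, we prove that none splits. The condition holds for $G\subset\GL_n(\FF_q)$ whenever $p\nmid q(q^2-1)$. We also show that the Hurwitz spaces of simple coverings with Weyl group of type $A$, $D$ or $E$ are irreducible in every characteristic. Type $A$ is a theorem of Christ, He and Tyomkin. The proofs use a cotangent line bundle to contract most of the locus of bad reduction.
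\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns Hurwitz spaces of Galois coverings of the projective line in a characteristic $p$ that {\em divides the order of the Galois group}. We prove an existence theorem and an irreducibility theorem for coverings whose local monodromies are pseudo-reflections. Examples are the Galois closures of simple coverings, their analogues for other Weyl groups, and coverings whose local monodromies are transvections in a finite classical group.

Over $\CC$, Riemann's existence theorem identifies coverings with tuples of group elements, and components of Hurwitz spaces with braid orbits of tuples. Grothendieck proved that tame coverings in characteristic $p$ lift to characteristic zero, and that for groups of order prime to $p$ the two theories agree \cite{SGA1}. Fulton used specialization to prove that the space of simple $d$-sheeted coverings is irreducible for $p>d$ \cite{Ful}.

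When $p$ divides the order of the group, two questions arise for each braid orbit. Does it occur in characteristic $p$? If so, do the coverings that realize it form an irreducible family? The difficulty is that a covering may become inseparable under reduction even though its branch points stay apart.

The first question has been studied through stable reduction, mostly for three or four branch points and cyclic Sylow $p$-subgroups \cite{Ray,BW,BO,Obu}, through limit linear series \cite{Oss}, and through special constructions \cite{Kat,BBCL}. Complete Hurwitz spaces in bad characteristic are studied in \cite{AO,Hip}. On the second question, Christ, He and Tyomkin recently removed the restriction $p>d$ from Fulton's theorem \cite{CHT}. They map the covering curves to $\PP^1\times\PP^1$ and apply tropical geometry to the resulting Severi varieties. That step is particular to the symmetric group. Our approach works with the Galois coverings themselves, and it gives a different proof of their theorem as a special case.

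\subsection{Main Results}

Let $k$ be an algebraically closed field of characteristic $p$ and $G$ a finite group. Fix a finite-dimensional representation $V$ of $G$ over a field $\Lambda$, which is either $\CC$ or a finite field of characteristic different from $p$. We assume that the kernel of $V$ has order prime to $p$. The {\em rank} of a subgroup $T\subset G$ is $\rk(T):=\codim V^T$, and the rank of an element is that of the subgroup it generates. A {\em pseudo-reflection} is a non-trivial element of rank at most one.

For $b\ge2$, let $\Ni_b$ be the set of tuples $(\tau_1,\dots,\tau_b)$ of pseudo-reflections generating $G$ such that the $\tau_i$ and the product $\tau_1\cdots\tau_b$ have order prime to $p$. The braid group $B_b$ acts on $\Ni_b$. Let $\cH_k$ be the Hurwitz space of connected tame $G$-coverings of $\PP^1_k$ with a chosen point over $\infty$ and with $b$ further branch points, at which the inertia groups are generated by pseudo-reflections (\S\ref{ss:hur}). Lifting to characteristic zero defines a map
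\[
\lambda\colon \pi_0(\cH_k)\longrightarrow \Ni_b/B_b .
\]
The space $\cH_k$ is smooth, so its connected components are irreducible. Our first result says that every braid orbit occurs.

\begin{ThmA}
The map $\lambda$ is surjective.
\end{ThmA}

There is no condition on $p$, on $b$, or on the Sylow $p$-subgroups of $G$, and the monodromy at $\infty$ may have any rank. The statement fails for local monodromies of rank two, and it fails for representations in characteristic $p$ (Example~\ref{ex:sharp}). Since every $2\times 2$ matrix is a multiple of a matrix fixing a line, Theorem~A solves the existence problem for all tame ramification types in $\PGL_2(\FF_q)$ when $p\nmid 2q$ (Corollary~\ref{cor:pgl}).

For an element $g$ of order $p$ and rank two, let $G_g$ be the subgroup of elements that fix $V^g$ pointwise and preserve the plane $(g-1)V$.

\begin{ThmB}
Suppose that one of the following holds:
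\begin{enumerate}
\item no element of order $p$ has rank two;
\item $p=3$, and $G_g$ is isomorphic to a subgroup of $S_3$ for every $g$ of order $3$ and rank two.
\end{enumerate}
Then $\lambda$ is bijective. In particular, this is so for $G\subset\GL_n(\FF_q)$ if $p\nmid q(q^2-1)$, and for $G\subset\GL_n(\FF_2)$ if $p$ is odd.
\end{ThmB}

Every prime not dividing $q$ divides $|\GL_n(\FF_q)|$ for large $n$, whereas the excluded set in Theorem~B does not depend on $n$.

Our third result concerns Weyl groups. Call a connected $W$-covering of $\PP^1$ {\em simple} if each non-trivial inertia group is generated by a reflection and, when $p=2$, the different has exponent $2$ at each ramification point. The definition for $p=2$ follows \cite{CHT}; these coverings are wild.

\begin{ThmC}
Let $W$ be the Weyl group of an irreducible root system. If the root system is of type $A$, $D$ or $E$, then in every characteristic the space of simple $W$-coverings of $\PP^1$ with a given number of branch points is irreducible whenever it is non-empty. The same holds for types $B$, $C$ and $F_4$ if $p\ne2$, and for $G_2$ if $p\ne2,3$, with the number of branch points fixed in each class of reflections.
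\end{ThmC}

Over $\CC$ this is a theorem of Kanev \cite{Kan}, which we use. For $W=S_d$, taking the quotient by $S_{d-1}$ gives the irreducibility statement of \cite[Theorem~A]{CHT}.

We do not know whether the hypothesis of Theorem~B is necessary, and we do not treat the characteristics excluded in Theorem~C. Theorem~A concerns braid orbits; it does not say which individual coverings have good reduction.

\subsection{The ideas of the proofs}

Take a component of the Hurwitz space in characteristic zero, and close it up over a $p$-adic ring in a moduli space of stable curves with $G$-action. The special fiber has many extra components, which parametrize inseparable coverings. We do not try to describe them.

Instead, we use the cotangent line $\psi$ at the chosen point over $\infty$. Keel proved that $\psi$ is semiample on the moduli space of stable curves in characteristic $p$. This is false in characteristic zero, but it is true on a Hurwitz space, where $\psi$ comes from genus zero. A theorem of Witaszek combines the two statements. We obtain a normal projective model $N$ of the component, whose special fiber remembers only the irreducible component of the stable curve through the chosen point. That curve is always a separable covering of the line, possibly wild. We call it the {\em outer covering}.

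We then count the moduli of outer coverings. Suppose that $m$ branch points come together at a point where $V$ has Swan conductor $s$, and let $T$ be the monodromy group of the residue disc. Deligne's formula for vanishing cycles gives $s+\rk(T)\le m$. The local Fourier transform shows that the wild ramification has at most $s$ moduli. Together with its position, the point therefore carries at most $m+1-\rk(T)$ of the original $m$ parameters.

In the situation of Theorem~A, elements of order $p$ have rank at least two. So the general point of each component of the special fiber of $N$ is a tame covering with distinct branch points, which proves existence. For irreducibility, we use that the special fiber of a normal model is connected in codimension one. In codimension one only groups $T$ of rank at most two occur, and under our hypotheses they can be treated by hand.

\subsection{Reading guide}

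Section~\ref{s:pre} fixes notation and states the results that we quote. In Section~\ref{s:desc} we bound the number of moduli of a wild covering; only Corollary~\ref{cor:moduli} is used later. Section~\ref{s:con} constructs $N$ and proves the main dimension estimate, Proposition~\ref{prop:codim}. Theorem~A is deduced in Section~\ref{s:ex}, and Theorems~B and~C in Section~\ref{s:irr}.

\section{Preliminaries}\label{s:pre}

\subsection{Notation and conventions}

Components do not change under extension of an algebraically closed field, so we take $k=\overline\FF_p$. We write $R$ for the ring of integers of a finite extension $K$ of the fraction field of the Witt ring $W(k)$, enlarged when necessary. We fix an isomorphism $\overline K\cong\CC$.

If $\Lambda=\CC$, we replace $V$ by its reduction modulo a prime not dividing $p|G|$. This preserves ranks. It also preserves the groups $G_g$, since for semisimple $V$ we have $G_g=\{h:\rk\langle g,h\rangle=2\}$. Thus $\Lambda$ is finite from now on. Its characteristic is denoted by $\ell$, and $n:=\dim V$.

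An element of order $p$ acts on $V$ semisimply and non-trivially. If $G$ is generated by elements of order prime to $p$, then it also has determinant one. In that case
\begin{equation}\label{eq:ranktwo}
\rk(g)\ge2\quad\text{for every $g\in G$ of order $p$.}
\end{equation}

\subsection{Hurwitz spaces and stable $G$-curves}\label{ss:hur}

Let $\cH$ be the stack over $W(k)$ of pairs $(Y,y)$ of the following kind. The curve $Y$ is smooth, projective and connected, and $G$ acts faithfully on it, with quotient of genus zero and with stabilizers of order prime to $p$. The image of $y\in Y$ in the quotient is called $\infty$. There are exactly $b$ branch points other than $\infty$, and their inertia groups are generated by pseudo-reflections. We do not fix a coordinate on the quotient, which makes no difference to components.

By tame deformation theory, $\cH$ is smooth of relative dimension $b-2$ \cite{Wew}. By Riemann's existence theorem, the components of $\cH_{\overline K}$ correspond to $\Ni_b/B_b$. By smoothness, each component of $\cH_k$ lies in the closure of exactly one of them. This defines $\lambda$.

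A {\em stable $G$-curve} is a stable curve with an unordered set $D$ of marked points, a distinguished point $y\in D$, and an action of $G$ preserving $D$. A covering gives such a curve if we mark the fibers over $\infty$ and over the branch points. Automorphism schemes of stable curves are finite and unramified. Hence, for fixed genus $h$ and $|D|=\nu$, stable $G$-curves form a stack $\cM$ over $R$ that is finite over $[\overline\cM_{h,\nu}/S_{\nu-1}]$. Its coarse space $M$ is projective. The cotangent line at $y$ defines a $\QQ$-line bundle $\psi$ on $M$.

\subsection{Four known theorems}

\begin{thm}[Keel {\cite[Theorem~0.4]{Kee}}]\label{thm:keel}
In characteristic $p$, the cotangent line at a marked point is semiample on $\overline M_{h,\nu}$. It has positive degree on every complete irreducible curve that meets $M_{h,\nu}$.
\end{thm}

\begin{thm}[Witaszek {\cite[Theorem~1.2]{Wit}}]\label{thm:wit}
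A line bundle on a proper $R$-scheme is semiample if its restrictions to the generic and special fibers are semiample.
\end{thm}

\begin{thm}[Zariski, Hartshorne, Grothendieck]\label{thm:conn}
Let $N$ be a normal, projective and flat $R$-scheme with geometrically irreducible generic fiber. Then the complement in $N_k$ of any closed subset of codimension at least two is connected.
\end{thm}

Indeed, $N_k$ is connected by Zariski's connectedness theorem. The completed local rings of $N$ are normal domains. By \cite[XIII, Th\'eor\`eme~2.1]{SGA2}, the local rings of $N_k$ of dimension at least two therefore have connected punctured spectra, and the assertion follows as in \cite{Har}.

\begin{thm}[Deligne; see {\cite[Th\'eor\`eme~5.1.1]{Lau81}}]\label{thm:del}
Let $P_1,\dots,P_m\in\AAA^1(R)$, $m\ge1$, be distinct sections through $a\in\AAA^1(k)$. Let $\cF$ be a locally constant sheaf of $n$-dimensional $\Lambda$-vector spaces on their complement in a neighborhood of $a$ in $\AAA^1_R$, and let $u$ be the inclusion of this complement. If $\Delta$ is the geometric generic fiber of the henselization at $a$, then
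\[
\dim H^1(\Delta,u_!\cF)=(m-1)n-\Sw_a(\cF_k).
\]
\end{thm}

\subsection{Patching}\label{ss:patch}

Let $S$ be a complete Noetherian local ring with algebraically closed residue field $\kappa$. Let $a_j$ be finitely many points of $\PP^1(\kappa)$, with local parameters $x_j$ on $\PP^1_S$. Suppose we are given a $G$-torsor over $\PP^1_\kappa\setminus\{a_j\}$, and finite flat $S[[x_j]]$-algebras with $G$-action whose restrictions to $\kappa((x_j))$ are identified with those of the torsor. These data come from a unique finite flat $G$-scheme over $\PP^1_S$, which is functorial in the local algebras. To see this, lift the torsor uniquely over each Artinian quotient of $S$, glue by \cite{BL}, and apply Grothendieck's existence theorem.

\section{A descent result}\label{s:desc}

The goal of this section is to show that wild ramification has at most as many moduli as its Swan conductor. Let $\Omega\supset k$ be algebraically closed, and let $I_\Omega$ be the absolute Galois group of $\Omega((t))$. For an algebraically closed subfield $\Omega_0$, the map $I_\Omega\to I_{\Omega_0}$ is surjective. A homomorphism $\rho$ out of $I_\Omega$ {\em descends} to $\Omega_0$ if it factors through $I_{\Omega_0}$. Write $\mu(\rho)$ for the least transcendence degree over $k$ of a field to which $\rho$ descends.

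\begin{lem}\label{lem:local}
For every continuous homomorphism $\rho\colon I_\Omega\to G$, we have $\mu(\rho)\le\Sw(\rho^*V)$.
\end{lem}

This is a geometric form of a consequence of Henniart's count of local Galois representations. The use of the local Fourier transform in the proof is his idea \cite{Hen}.

\begin{proof}
For a continuous $\overline\QQ_\ell$-representation $U$ of $I_\Omega$, let $\mu(U)$ refer to its semisimplification. We first show that $\mu(U)\le\Sw(U)$, using two facts.

(a) The local Fourier transform $\mathrm F=\mathrm F^{(0,\infty)}$ is an equivalence between all representations of $I_\Omega$ and those with slopes less than one. It preserves Swan conductors and takes slope $a/e$ to $a/(a+e)$ \cite[Th\'eor\`eme~2.4.3]{Lau87}. It is defined by vanishing cycles, so it commutes with extension of the algebraically closed base field.

(b) An irreducible representation of integral slope $a\ge1$ has a twist of smaller slope by a character $\chi$ with $\mu(\chi)\le1$. Indeed, write $a=a_0p^i$ with $p\nmid a_0$. For $c\in\Omega$, let $\chi_c$ be the Artin--Schreier--Witt character of the vector $(ct^{-a_0},0,\dots,0)$ of length $i+1$. The graded piece $I_\Omega^a/I_\Omega^{a+}$ is abelian, and the refined Swan conductor embeds its character group in $\Omega\, t^{-a}\,dt/t$. The image of $\chi_c$ is $\pm a_0c^{p^i}t^{-a}\,dt/t$; see \cite{Sai,AS}. Hence every character of the graded piece is the restriction of some $\chi_c$, and in particular is invariant under conjugation. By Clifford's theorem, $I_\Omega^a$ acts on our representation through a single such character. Twist by $\chi_c^{-1}$.

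We argue by induction on $\Sw(U)$. As $\mu$ is subadditive and $\Sw$ is additive, we may assume that $U$ is irreducible. If it is tame, it descends to $k$. Otherwise it has a single slope $a/e>0$, written in lowest terms. Choose $m\ge1$ prime to $p$ such that $me=1+ha$ with $h\ge0$. Let $U_1$ be the representation induced from $U$ along $\Omega((t^m))\subset\Omega((t))$. It has slope $a/(1+ha)$ and the same Swan conductor as $U$.

By (a), $U_1=\mathrm F^h(U_2)$, where $U_2$ has slope $a$ and again the same Swan conductor. By (b) and the induction hypothesis, each constituent $U'$ of $U_2$ satisfies $\mu(U')\le 1+(\Sw(U')-1)$. Finally, $U$ is a constituent of the restriction of $U_1$. Therefore
\[
\mu(U)\le\mu(U_1)\le\mu(U_2)\le\Sw(U).
\]

Now let $J$ be the image of $\rho$ and $P$ its wild inertia subgroup. The group $J$ is solvable. By the Fong--Swan theorem \cite[Theorem~38]{Ser}, the semisimplification of $V|_J$ over $\overline\Lambda$ lifts to a representation $U$ in characteristic zero. Since $\ell\ne p$, the representation $U$ is faithful on $P$ and has the same Swan conductor as $V$. So $J$ embeds in $\GL(U)\times J/P$, and $\rho$ descends to every field to which $U$ descends.
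\end{proof}

\begin{lem}\label{lem:global}
A Galois covering of $\PP^1_\Omega$ is defined over $\Omega_0$ if its branch points are defined over $\Omega_0$ and its local monodromy homomorphisms descend to $\Omega_0$.
\end{lem}

\begin{proof}
Spread out the \'etale part of the covering over a smooth affine $\Omega_0$-variety $B$, keeping the branch points constant. At a branch point, the isomorphisms with the constant local torsor form a finite \'etale scheme over $\cO(B)((t))$. By assumption it has an $\Omega((t))$-point. By Newton's lemma, the coefficients of this point lie in a finitely generated $\cO(B)$-algebra. After replacing $B$ by a variety that dominates it, the local torsors are therefore constant. Gluing in their constant integral closures \cite{BL} gives a smooth proper family of coverings.

By \S\ref{ss:patch}, this family is constant over the completion of $B$ at a closed point. The scheme of isomorphisms with the corresponding constant family is of finite type over $B$ and has a section over the completion. So it dominates $B$, and it has a point over $\Omega$.
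\end{proof}

\begin{cor}\label{cor:moduli}
Consider a family of smooth curves $C$ over an irreducible $k$-variety $B$, with a faithful action of a subgroup $G_0\subset G$ and quotient $\PP^1$. Suppose that $C\to\PP^1$ is tame over $\infty$ and \'etale outside $\infty,a_1,\dots,a_r$, and that $C$ is stable when the fibers over these points are marked. Let $\rho_j$ be the local monodromy of the geometric generic fiber at $a_j$. Then the image of $B$ in the moduli space of marked curves has dimension at most
\[
\sum_{j}\bigl(1+\mu(\rho_j)\bigr)-2\ \le\ \sum_j\bigl(1+\Sw_{a_j}(V)\bigr)-2 .
\]
\end{cor}

\begin{proof}
Enlarge the family by allowing all affine changes of the coordinate on $\PP^1$. By Lemma~\ref{lem:global}, its geometric generic fiber, together with the points $a_j$, is defined over a field of transcendence degree at most $\sum(1+\mu(\rho_j))$. This bounds the number of moduli of the pairs consisting of the marked curve and its map to $\PP^1$. A stable curve has finitely many automorphisms, so each marked curve gives a two-dimensional family of such pairs. The second inequality is Lemma~\ref{lem:local}.
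\end{proof}

\section{The contracted Hurwitz space}\label{s:con}

Fix a braid orbit $\fo$ of $b$-tuples of pseudo-reflections that generate $G$ and whose product has order prime to $p$. In this section the entries themselves may have any order. Let $H$ be the corresponding component of the Hurwitz space of pairs $(Y,y)$ over $K$, where $K$ is so large that $H$ is geometrically irreducible. Let $X$ be the normalization of the closure of its image in $M$.

\begin{lem}
The bundle $\psi$ is semiample on $X$. It defines a birational morphism $c\colon X\to N$ with connected fibers onto a normal, projective and flat $R$-scheme of relative dimension $b-2$.
\end{lem}

\begin{proof}
On $X_k$, semiampleness follows from Theorem~\ref{thm:keel}, after taking norms under $S_{\nu-1}$. On $X_K$, passing to the quotient by $G$ defines a generically finite morphism to $\overline M_{0,b+1}/S_b$. A multiple of $\psi$ is the pullback of the cotangent line at $\infty$, which is semiample and big \cite{Kap}. Apply Theorem~\ref{thm:wit} and take the Stein factorization.
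\end{proof}

\subsection{Outer coverings}

By flatness, each point of $X(k)$ is the stable reduction of a covering in $H$. We need to describe such reductions in equal characteristic as well. A {\em special point} of a component of a stable curve is a marked point or a node.

\begin{lem}\label{lem:outer}
Let $\cY$ be a stable $G$-curve over a complete discrete valuation ring $A$ with residue field $k$. Suppose that its generic fiber is a smooth $G$-covering of $\PP^1$, that the marked points are rational and include all ramification points, and that the stabilizer of $y$ has order prime to $p$. Let $C$ be the component of $\cY_k$ through $y$.

Then there is a model $\PP^1_A$ of the quotient with the following properties. The point $y$ maps to $\infty$, and the other orbits of marked points map to sections $P_i\in\AAA^1(A)$. The normalization $\cY'$ of $\PP^1_A$ in the generic fiber is \'etale outside $\infty$ and the $P_i$. Its special fiber is reduced, and the normalization of that fiber is the disjoint union of the translates of $C$. The special points of $C$ are the points over $\infty$ and over the reductions of the $P_i$.
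\end{lem}

\begin{proof}
An element that acts trivially on $C$ fixes the section $y$, because the marked sections are disjoint. The stabilizer of $y$ has order prime to $p$, so it acts faithfully on the tangent line to $C$ at $y$. Hence $\cY\to\cY/G$ is \'etale at the generic point of $C$.

The quotient $\cY/G$ is a semistable curve of genus zero \cite[Proposition~10.3.48]{Liu}. Contract all components of its special fiber except the image of $C$, and call the result $\PP^1_A$. No contracted component and no other orbit of marked points meets the image of $y$, which we take to be $\infty$. Purity of the branch locus gives the assertion about \'etaleness. The fiber $\cY'_k$ is generically reduced and has no embedded points, so it is reduced.

The map $\cY\to\cY'$ has connected fibers and contracts the components that are not translates of $C$. Away from the marked sections, $\cY'$ is smooth over $A$, so the map is an isomorphism there by stability. Every point of $\cY'_k$ over the reduction of a $P_i$ lies on a marked section. Its fiber in $\cY$ is thus either a single marked point or a connected union of components. It follows that the translates of $C$ are smooth and disjoint, with the stated special points.
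\end{proof}

\begin{defn}
Let $x\in X(k)$, and write it as the reduction of a curve $\cY$ over $R$ with generic fiber in $H$. Let $G_0$ be the stabilizer of $C$. The $G_0$-covering $C\to\PP^1_k$ is the {\em outer covering} of $x$. The distinct reductions $a_1,\dots,a_r$ of the branch points $P_1,\dots,P_b$ are its {\em clusters}. Choose $u_j\in C$ over $a_j$, and set:
\begin{itemize}
\item $m_j$, the number of branch points reducing to $a_j$;
\item $s_j$, the Swan conductor of $V$ at $a_j$ for the outer covering;
\item $T_j\subset G$, the stabilizer of the image of $u_j$ in $\cY'$.
\end{itemize}
The {\em defect} of the cluster is $d_j:=m_j-1-s_j$, and the defect of $x$ is $d(x):=\sum_jd_j$.
\end{defn}

These data depend only on $x$. Indeed, $T_j$ is the stabilizer of the fiber of $\cY\to\cY'$ through $u_j$, and $m_j$ is the number of $G$-orbits of marked points that meet it. This fiber is $u_j$ itself, or the connected part of $\cY_k$ attached at $u_j$ that remains when the translates of $C$ are removed. The group $T_j$ contains the inertia group of $C$ at $u_j$. It also contains an inertia group of each $P_i$ in the cluster.

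\begin{lem}\label{lem:fiber}
The outer covering, with its special points and the data $m_j$ and $T_j$, is constant on the fibers of $c$.
\end{lem}

\begin{proof}
The fibers are connected. So it suffices to consider a family of stable $G$-curves over a smooth complete curve $\Gamma$ that maps to a fiber. Pass to a finite cover of $\Gamma$ over which the components and nodes of the generic member are defined, and over which each normalized component, marked by its special points, has a stable model. By uniqueness of stable models, the family is glued from these models.

On the model containing $y$, the bundle $\psi$ has degree zero. By Theorem~\ref{thm:keel}, this model is smooth and isotrivial. Its group action is then constant, since automorphism schemes are unramified. The other models are glued in the same pattern in every fiber, so $m_j$ and $T_j$ are constant too.
\end{proof}

We may therefore speak of the outer covering and the defect of a point $z\in N(k)$.

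\subsection{The dimension estimate}

\begin{lem}\label{lem:cond}
For each cluster, $s_j+\rk(T_j)\le m_j$. The same holds with the rank computed in the dual of $V$. In particular, $d_j\ge\rk(T_j)-1$ and $d_j\ge0$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{thm:del} at $a_j$ to the sheaf $\cF$ defined by $\cY'$ and $V$. Since $\cY'_k$ is reduced, $\cY'$ stays normal after any finite extension of $R$. So the monodromy group of $\cF$ on $\Delta$ is $T_j$, and $H^0(\Delta,u_*\cF)=V^{T_j}$. The quotient $u_*\cF/u_!\cF$ is supported at the $m_j$ branch points, and its stalks have dimension at least $n-1$. The long exact sequence gives
\[
m_j(n-1)-\dim V^{T_j}\le\dim H^1(\Delta,u_!\cF)=(m_j-1)n-s_j ,
\]
which is the first inequality. The dual of $V$ has the same pseudo-reflections and Swan conductors. Finally, $d_j\ge0$ is clear if $s_j=0$. If $s_j>0$, then $\rk(T_j)\ge1$.
\end{proof}

\begin{prop}\label{prop:codim}
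The points of defect at least $e$ lie in a closed subset of $N_k$ of codimension at least $e$.

More precisely, let $B\subset X_k$ be an irreducible locally closed subset. Let $\rho_j$ be the local monodromies, at the clusters, of the outer covering of its geometric generic point. Then
\[
\codim\overline{c(B)}\ \ge\ \sum_j\bigl(m_j-1-\mu(\rho_j)\bigr)\ \ge\ \sum_jd_j .
\]
\end{prop}

\begin{proof}
After shrinking $B$ and passing to a finite cover, the outer coverings form a family with constant $m_j$ and $s_j$. Let $\varphi$ be the map from $B$ to the moduli space of marked curves that sends a point to $C$ with its special points.

Consider a curve in a fiber of $\varphi$. As in the proof of Lemma~\ref{lem:fiber}, the degree of $\psi$ on its closure is computed on the stable model of a constant marked curve. This degree is zero, so $c$ contracts the curve. Hence $\dim c(B)\le\dim\varphi(B)$. Since $\dim N_k=\sum m_j-2$, Corollary~\ref{cor:moduli} gives the inequalities. The first assertion follows by Noetherian induction on $X_k$.
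\end{proof}

\section{Existence of tame coverings}\label{s:ex}

\begin{lem}\label{lem:kummer}
Suppose that $\fo\subset\Ni_b$ and $d_j=0$. Then $m_j=1$, and $T_j$ is cyclic of order $e$ prime to $p$. Near $a_j$, each branch of $\cY'$ is a Kummer covering $w^e=x-P_i$. In particular, the outer covering of a point of defect zero belongs to $\cH_k$ and is the reduction of a covering in $H$.
\end{lem}

\begin{proof}
Lemma~\ref{lem:cond} gives $\rk(T_j)\le1$. By \eqref{eq:ranktwo}, the order of $T_j$ is prime to $p$. So $s_j=0$ and $m_j=1$, and Abhyankar's lemma gives the local form. If this holds at every cluster, then $\cY'$ is smooth over $R$ with disjoint marked sections. Thus $\cY'=\cY$, and $\cY_k$ is a smooth, connected, tame covering.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Let $\fo\subset\Ni_b$ be a braid orbit. The fiber $N_k$ is non-empty because $N$ is projective over $R$. By Proposition~\ref{prop:codim}, it has a point of defect zero. By Lemma~\ref{lem:kummer}, the outer covering of this point lies on a component of $\cH_k$ that $\lambda$ maps to $\fo$.
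\end{proof}

\begin{cor}
The component of the complex Hurwitz space attached to a braid orbit in $\Ni_b$ is defined over a number field unramified at $p$.
\end{cor}

\begin{proof}
By Theorem~A and the smoothness of $\cH$, the component has a point over the fraction field of $W(k)$. So the inertia group fixes it. This holds for every choice of the isomorphism $\overline K\cong\CC$.
\end{proof}

\begin{cor}\label{cor:pgl}
Suppose that $p\nmid2q$. Let $g_0,\dots,g_b\in\PGL_2(\FF_q)$, $b\ge2$, be non-trivial elements of order prime to $p$ with product one. Then the corresponding component of the complex Hurwitz space contains a covering with good reduction at $p$. In particular, there is a tame covering of $\PP^1_k$ with group $\langle g_0,\dots,g_b\rangle$ and these inertia classes.
\end{cor}

\begin{proof}
For $i\ge1$, lift $g_i$ to a matrix $\tau_i\in\GL_2(\FF_{q^2})$ with an eigenvalue $1$. It is a pseudo-reflection of the same order as $g_i$. The $p$-part of $\tau_1\cdots\tau_b$ is a scalar, because $g_0$ has order prime to $p$. It has determinant one, so it is trivial as $p$ is odd. Apply Theorem~A to $\langle\tau_1,\dots,\tau_b\rangle$ and divide by the scalars.
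\end{proof}

\begin{ex}\label{ex:sharp}
(1) The group $A_4$ is generated by two $3$-cycles whose product is a $3$-cycle. They have rank two in the standard representation. A tame covering of this type is an \'etale $(\ZZ/2)^2$-covering of an elliptic curve. None exists in characteristic $2$.

(2) For odd $p$, the group $(\ZZ/p)^2\rtimes\{\pm1\}$ embeds in $\GL_3(\FF_p)$ as the matrices with first row $(\pm1,*,*)$ that otherwise agree with the identity. It is generated by three pseudo-reflections of order two, whose product has order two. A tame covering of this type is an \'etale $(\ZZ/p)^2$-covering of an elliptic curve. None exists in characteristic $p$.
\end{ex}

\section{Irreducibility of Hurwitz spaces}\label{s:irr}

We treat two cases together.
\begin{itemize}
\item In the {\em tame case}, $\fo\subset\Ni_b$ and the hypothesis of Theorem~B holds. We let $\cS$ be the coarse space of $\cH_k$.
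\item In the {\em wild case}, $p=2$, the group $G$ is a Weyl group of type $A$, $D$ or $E$, $V$ is its reflection representation, and the tuples in $\fo$ have product one. We let $\cS$ be the coarse space of simple $G$-coverings over $k$ with $b/2$ branch points and a chosen unramified point $y$.
\end{itemize}
In both cases $\dim\cS\le b-2$, by Corollary~\ref{cor:moduli}.

\subsection{Points of defect at most one}

Call a cluster {\em Kummer} if it is as in Lemma~\ref{lem:kummer}. Call it {\em symmetric} if $T_j$ is $S_2$, $S_2\times S_2$ or $S_3$, acting on $V$ by its reflection representation plus a trivial one.

\begin{lem}\label{lem:types}
Let $z\in N(k)$ have defect at most one. Then either all the groups $T_j$ have order prime to $p$, or every cluster is Kummer or symmetric.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:cond}, each $T_j$ has rank at most two. In the wild case, $T_j$ therefore lies in a parabolic subgroup of type $A_1$, $A_1\times A_1$ or $A_2$. It contains a reflection, so the cluster is symmetric.

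In the tame case, suppose that some $T_j$ contains an element $g$ of order $p$. By \eqref{eq:ranktwo}, both $g$ and $T_j$ have rank two, and $d_j=1$. The other clusters have defect zero, so they are Kummer. We have $V^{T_j}=V^g$. The same equality for the dual representation shows that $T_j$ preserves $(g-1)V$. Thus $T_j\subset G_g$, and we are in case (2) of Theorem~B. Since $T_j$ also contains a non-trivial element of order prime to $3$, it is $S_3$. It acts on the plane $(g-1)V$ by the reflection representation.
\end{proof}

Consider a symmetric cluster, and write $T_j=\prod_\alpha S_{e_\alpha}$. Let $x$ be a local parameter at $a_j$. Outside the branch divisor, the branch of $\cY'$ through $u_j$ is a $T_j$-torsor over $R[[x]]$. Each factor $S_{e_\alpha}$ gives a covering of degree $e_\alpha$. Let $B_\alpha$ be the normalization of $R[[x]]$ in this covering.

The algebra $B_\alpha$ is local. It is free over $R[[x]]$, being normal of dimension two. Its reduction $\overline B_\alpha$ is an order in a normal $k[[x]]$-algebra $\widetilde B_\alpha$, which is determined by the outer covering and $T_j$. Let $\beta_\alpha$ be the number of factors of $\widetilde B_\alpha$, and set $\delta_\alpha:=\dim_k\widetilde B_\alpha/\overline B_\alpha$.

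Each branch point is a simple zero of the discriminant of exactly one $B_\alpha$. Reducing the discriminants and applying the conductor--discriminant formula gives
\begin{equation}\label{eq:disc}
m_j=s_j+\sum_\alpha(e_\alpha-\beta_\alpha+2\delta_\alpha).
\end{equation}

\begin{lem}\label{lem:orders}
If $d_j\le1$, then either all $\delta_\alpha$ vanish, or $T_j=S_2$ and $\delta_\alpha=d_j=1$. In both cases, the $\overline B_\alpha$ are the only orders in the $\widetilde B_\alpha$ of total colength $\sum\delta_\alpha$. Each of them is generated over $k[[x]]$ by one element.
\end{lem}

\begin{proof}
Since $\overline B_\alpha$ is local, $\delta_\alpha\ge\beta_\alpha-1$. So \eqref{eq:disc} gives
\[
d_j+1\ \ge\ \sum_\alpha(e_\alpha-1+\delta_\alpha)=\rk(T_j)+\sum_\alpha\delta_\alpha ,
\]
which proves the first assertion. If $\delta_\alpha=0$, then $\overline B_\alpha$ is a discrete valuation ring, and a uniformizer generates it. An order of colength one in a quadratic algebra $\widetilde B$ is $k[[x]]+x\widetilde B$, and every quadratic order has one generator.
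\end{proof}

\begin{lem}\label{lem:general}
Let $Z$ be an irreducible component of $N_k$. The outer coverings of its general points belong to $\cS$, and they are dense in an irreducible component $\cS(Z)$ of $\cS$. At such points, $m_j=1$ in the tame case and $m_j=2$ in the wild case.
\end{lem}

\begin{proof}
Apply Proposition~\ref{prop:codim} to a component of $X_k$ that dominates $Z$. It gives $\mu(\rho_j)=s_j=m_j-1$ for all $j$, so the defect is zero. In the tame case, Lemma~\ref{lem:kummer} applies.

In the wild case, $T_j=S_2$ by Lemma~\ref{lem:cond}, and $\delta_\alpha=0$ by Lemma~\ref{lem:orders}. So $\cY'_k$ is smooth. It is also connected, so $G_0=G$. A ramified quadratic extension of Swan conductor $s$ has $s$ odd, and it is given by $w^2+w=\sum c_it^{-i}$ with $i\le s$ positive and odd. Hence $s_j=\mu(\rho_j)\le(s_j+1)/2$. Thus $s_j=1$ and $m_j=2$, and the covering is simple.

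In both cases the outer coverings form an irreducible family. By the proof of Proposition~\ref{prop:codim}, it has at least $\dim Z=b-2$ moduli. So it is dense in a component of $\cS$.
\end{proof}

\subsection{Comparing two components}

The following construction is used twice. Let $z$ be a point of a component $Z$ of $N_k$, with outer covering $C$. Choose a component of $X_k$ that dominates $Z$, and a point of it over $z$. Choose an arc $\Spec k[[t]]$ in that component through this point, such that the outer covering $C_\eta$ of its generic point lies on $\cS(Z)$, lies on no other component of $\cS$, and has the values $m_j$ given in Lemma~\ref{lem:general}.

After a finite extension of $k[[t]]$, the arc carries a stable $G$-curve, and $C_\eta$ with its special points has a stable model $\cC$. As in Lemma~\ref{lem:fiber}, $\cC$ is one of the pieces from which that stable $G$-curve is glued. So the component of $\cC_k$ through $y$ is $C$, with the same special points. We call $\cC$ a {\em degeneration from $Z$ to $z$}.

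Lemma~\ref{lem:outer} applies to $\cC$ and gives a finite covering $\cC'\to\PP^1_{k[[t]]}$. The fiber of $\cC\to\cC'$ through $u_j$ is contained in the corresponding fiber for the whole stable curve. So its stabilizer is contained in $T_j$. Counting orbits of marked points shows that the number of branch points of $C_\eta$ reducing to $a_j$ is $m_j$ in the tame case and $m_j/2$ in the wild case.

\begin{prop}\label{prop:link}
If two components $Z_1,Z_2$ of $N_k$ meet at a point $z$ of defect at most one, then $\cS(Z_1)=\cS(Z_2)$.
\end{prop}

\begin{proof}
We follow the two alternatives of Lemma~\ref{lem:types}.

Case 1: {\em All the groups $T_j$ have order prime to $p$.} For each point of $c^{-1}(z)$, all point stabilizers of the stable $G$-curve have order prime to $p$. This curve is the stable reduction of a covering with marked ramification points, so it is a tame admissible covering. The deformations of such coverings are unobstructed \cite{Wew}, so $\cM$ is smooth over $R$ there.

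Consequently $X$ coincides with $M$ near $c^{-1}(z)$, and each point of $c^{-1}(z)$ lies on a single irreducible component of $X_k$. The fiber $c^{-1}(z)$ is connected, so it meets only one component of $X_k$. Hence $Z_1=Z_2$.

Case 2: {\em Every cluster is Kummer or symmetric.} For $i=1,2$, choose a degeneration $\cC_i$ from $Z_i$ to $z$ over $k[[t_i]]$. Choose coordinates so that both induce the same map $C\to\PP^1_k$. We will construct a family over $S:=k[[t_1,t_2]]$ that contains the generic fibers of both. First we define it near each cluster.

At a Kummer cluster, $\cC_i'$ has one branch point $P_i\in k[[t_i]]$, and its local equation is $w^e=x-P_i$. Over $S$ we take the equation $w^e=x-(P_1+P_2-a_j)$. At $\infty$ we take the constant Kummer covering.

At a symmetric cluster, the branches of $\cC_i'$ through the $T_j$-orbit of $u_j$ form a $T_j$-torsor outside the branch divisor. As before, it gives normal algebras $B_{\alpha,i}$, free of rank $e_\alpha$ over $k[[t_i,x]]$. Their reductions are orders in $\widetilde B_\alpha$. Each branch point contributes $1$ to the order of the discriminants in the tame case, and $2$ in the wild case. So the total is $m_j$, and \eqref{eq:disc} holds for these orders too. They therefore have the same total colength as the $\overline B_\alpha$, and by Lemma~\ref{lem:orders} they are equal to them.

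Write $\overline B_\alpha=k[[x]][w]/(q_\alpha)$ with $q_\alpha$ monic. Lifting the generator gives
\[
B_{\alpha,i}=k[[t_i,x]][w]/(q_{\alpha,i}),\qquad q_{\alpha,i}\equiv q_\alpha \pmod{t_i}.
\]
Set
\[
Q_\alpha:=q_{\alpha,1}+q_{\alpha,2}-q_\alpha\ \in\ S[[x]][w].
\]
This polynomial is monic, and it restricts to $q_{\alpha,1}$ and $q_{\alpha,2}$ on the two axes. Its splitting algebra, the universal algebra over which it is a product of ordered linear factors, is free of rank $e_\alpha!$. It is an $S_{e_\alpha}$-torsor wherever the discriminant is invertible. At this cluster we take the tensor product of the splitting algebras of the $Q_\alpha$.

Induce all these local coverings to $G$, and patch them with the \'etale part of the outer covering induced to $G$ (\S\ref{ss:patch}). The result is a finite flat $G$-scheme $\mathcal E\to\PP^1_S$.

Over the $i$-th axis, the splitting algebras map to the local algebras of $\cC'_i$, and this map is an isomorphism outside the discriminant. So there is a finite birational morphism from $\cC'_i$ to the restriction of $\mathcal E$. We claim that it is an isomorphism over $k((t_i))$. At a branch point in a symmetric cluster, exactly one $q_{\alpha,i}$ has a repeated root. It has a single such root, which is double, and it defines a smooth curve. \'Etale locally, the product of the splitting algebras is then a product of copies of the quadratic algebra of that double root. So the generic fiber of the restriction of $\mathcal E$ is smooth, which proves the claim.

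Smoothness is an open condition, so the generic fiber of $\mathcal E$ is smooth and geometrically connected. In the tame case it belongs to $\cS$, because tame ramification data are constant in smooth families. In the wild case, inertia groups and exponents of the different can only decrease under generization, and a wild different has exponent at least $2$. So again the generic fiber belongs to $\cS$.

The generic fibers of $\cC_1$ and $\cC_2$ are thus specializations of a single point of $\cS$. Each of them lies on only one component of $\cS$, so $\cS(Z_1)=\cS(Z_2)$.
\end{proof}

\begin{prop}\label{prop:one}
All points of $\cS$ that occur as outer coverings of points of $N(k)$, with $m_j=1$ for all $j$ in the tame case and $m_j=2$ for all $j$ in the wild case, lie on a single irreducible component of $\cS$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:codim} and Theorem~\ref{thm:conn}, any two components of $N_k$ are joined by a chain of components in which consecutive ones meet at a point of defect at most one. By Proposition~\ref{prop:link}, the component $\cS(Z)$ does not depend on $Z$.

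Let $C\in\cS$ be the outer covering of a point $z$ as in the statement. Choose a component $Z$ through $z$ and a degeneration $\cC$ from $Z$ to $z$. Each cluster of $z$ receives exactly one branch point of $C_\eta$, with the same inertia group and different. By the Riemann--Hurwitz formula, $C$ and $C_\eta$ have the same genus and the same number of special points. So the stable curve $\cC_k$ has no component other than $C$. Thus $C$ is a specialization of $C_\eta$, and it lies on $\cS(Z)$.
\end{proof}

\subsection{Proofs of Theorems B and C}

\begin{proof}[Proof of Theorem~B]
Surjectivity is Theorem~A. Let $\fo\subset\Ni_b$ be a braid orbit. Every point of a component of $\cH_k$ over $\fo$ is the reduction of a covering in $H$. So it gives a point of $X(k)$ and is its own outer covering, with all $m_j=1$. By Proposition~\ref{prop:one}, there is only one such component.

For the last sentence of the theorem, note that $G_g$ embeds in $\GL_2(\FF_q)$ when $G\subset\GL_n(\FF_q)$. The order of $\GL_2(\FF_q)$ is $q(q-1)^2(q+1)$, and $\GL_2(\FF_2)\cong S_3$.
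\end{proof}

\begin{proof}[Proof of Theorem~C]
Take $G=W$ and let $V$ be the reflection representation. Consider the generating tuples of reflections with product one and a given number of entries in each conjugacy class. By \cite{Kan}, they form at most one braid orbit up to simultaneous conjugation. For generating tuples with product one, conjugation is realized by braids. So they form at most one braid orbit $\fo$.

Choosing a coordinate on the quotient and forgetting an unramified point $y$ preserve irreducibility. It is therefore enough to consider pairs $(Y,y)$ with $y$ unramified.

Suppose that $p$ is odd. If $g$ has order $p$ and rank two, then $G_g$ is a parabolic subgroup of rank two. So $p=3$, and $G_g$ has type $A_2$ or $G_2$. Type $G_2$ occurs only when $W$ itself is of type $G_2$. Hence Theorem~B applies in all the stated cases.

Suppose that $p=2$, and let $(Y,y)$ be a simple covering with $b/2$ branch points. Near a ramification point it is given by an Eisenstein equation $w^2+xuw+xv=0$, with units $u,v\in k[[x]]$. Lift $u$ and $v$ to $W(k)[[x]]$. The discriminant $x(xu^2-4v)$ then has two distinct simple zeros in the residue disc.

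By \S\ref{ss:patch}, $Y$ lifts to a smooth $G$-curve whose generic fiber has $b$ branch points, with reflections as local monodromies. That fiber lies in the component $H$ attached to $\fo$. Its stable marked model is obtained by separating the pairs of ramification points with the same reduction. So its outer covering is $Y$, and all $m_j$ equal $2$. By Proposition~\ref{prop:one}, $\cS$ is irreducible.
\end{proof}

\end{document}
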